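# A uniform spectral gap for the planar Coulomb gas in a convex external field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Langevin dynamics of $N$ unlabelled charges in the plane, at the temperature of the random normal matrix model. Chafaï and Suzuki recently found its spectral gap for the potential $|z|^2$, using rotation invariance. We treat potentials with no symmetry. The gap is shown to be bounded below, uniformly in $N$, for every real-analytic, uniformly convex potential with bounded Hessian. The main step is an $N$-independent Friedrichs inequality for holomorphic observables. It is proved by deforming the droplet so that the variance of such an observable decreases at least twice as fast as the mean of its centred square can change. For quadratic potentials we compute the gap exactly.

## 1. Introduction

### 1.1. The Coulomb gas

Let $V:\mathbb C\to\mathbb R$ and $\Delta=\prod_{i<j}(z_i-z_j)$. The determinantal Coulomb gas is the probability measure
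$$
d\mathbb P=Z_N^{-1}|\Delta|^2e^{-N\sum_iV(z_i)}\,dA(z_1)\cdots dA(z_N),
$$
where $dA$ is area measure. It is reversible for the diffusion
$$
dz_i=-\nabla V(z_i)\,dt+\frac2N\sum_{j\ne i}\frac{z_i-z_j}{|z_i-z_j|^2}\,dt+\sqrt{2/N}\,dB_i .
$$
The rate of relaxation of the unlabelled configuration in $L^2(\mathbb P)$ is
$$
\lambda_N(V)=\inf_f\frac{\mathbb E|\nabla f|^2}{N\operatorname{Var}f}.
$$
Here $f$ is real, smooth, symmetric and non-constant, and $f,\nabla f$ grow at most polynomially. Symmetry matters, since $f=\operatorname{Re}z_1$ gives a quotient of order $1/N$.

We write $h=1/N$ and $\rho=\partial\bar\partial V$.

**Assumption 1.** The potential $V$ is real-analytic and has bounded Hessian. For some $c,C>0$ it satisfies $\rho\ge c$ and $\operatorname{Re}(z\,\partial V)\ge c|z|^2-C$.

Let $G_\nu(z)=\int(z-y)^{-1}d\nu(y)$. We call a probability measure $\nu$ *stationary* if it has bounded density and $G_\nu=\partial V$ on its support. The equilibrium measure $\mu$ is stationary. It equals $\pi^{-1}\rho\,1_S\,dA$ for a compact set $S$, the *droplet* [HM].

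### 1.2. State of the art

On the real line the logarithmic energy of ordered particles is convex, so a uniformly convex $V$ gives a uniform gap; see [CL]. In the plane the Hessian of the energy is unbounded below. Bolley, Chafaï and Fontbona [BCF] proved a Poincaré inequality for $V=|z|^2$ and fixed $N$. They asked whether the rate of relaxation can be independent of $N$, and listed more general confinements among their open problems. The case they considered has now been settled.

**Theorem 1.1 ([Ch], [Su]).** *For every $N$, $\lambda_N(|z|^2)=2$.*

The proof has two steps. Hörmander's estimate, applied to $f\Delta$, shows that a function of small energy is close to a holomorphic function $F$. Rotation invariance then gives $\mathbb EF^2=(\mathbb EF)^2$, so $F$ cannot be almost real without being almost constant.

Extensions and related uses of this argument appear in [Ch], [Ro] and [BL]. To our knowledge, all of them rely on symmetry for the second step. The uniform inequalities of [BM], [Ro] and [GLNW] for labelled particles concern the mean-field regime, where the exponent of $|\Delta|$ is of order $1/N$.

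We keep the first step and find a substitute for the second.

## 2. Main results

### 2.1. The spectral gap

**Theorem 2.1.** *Let $V$ be real-analytic, with $c\le\operatorname{Hess}V\le C$ for some $c,C>0$. Then*
$$
\inf_{N\ge1}\lambda_N(V)>0 .
$$

The order is optimal. Indeed, the Cramér–Rao inequality for translations, applied to $f=\sum\operatorname{Re}z_i$, gives $\lambda_N(V)\le C$.

Convexity serves only to verify three macroscopic conditions.

**Theorem 2.2.** *Let $V$ satisfy Assumption 1, and suppose that*

1. *$S$ is the closed interior of an analytic Jordan curve;*
2. *$G_\mu\ne\partial V$ at every point outside $S$;*
3. *$\mu$ is the only stationary measure.*

*Then $\inf_N\lambda_N(V)>0$.*

### 2.2. Holomorphic observables

The identity $\mathbb EF^2=(\mathbb EF)^2$ is replaced by a many-particle form of Friedrichs' inequality [Fr].

**Theorem 2.3.** *Let $V$ satisfy Assumption 1 and conditions 1 and 2. There are $\eta>0$ and $\vartheta<1$ such that, for large $N$, every symmetric holomorphic polynomial $F$ of degree at most $\eta N$ in each variable satisfies*
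$$
\big|\mathbb E(F-\mathbb EF)^2\big|\le\vartheta\,\mathbb E|F-\mathbb EF|^2 .
$$

Section 3 collects weighted estimates. Theorem 2.3 is proved in Section 4, and the other two theorems in Section 5. Section 6 treats quadratic potentials.

## 3. Weighted estimates

The weight will be deformed, so we work in a slightly larger class. Let $w=e^{-NW}$ with $W=V+hV_1+h^2V_2$, where $V_1,V_2\in C_c^\infty$ are real and $V$ is smooth with bounded Hessian. We call $w$ *admissible* if there are an analytic Jordan curve $\Gamma$, with closed interior $S$, and a function $U$, harmonic near $\overline{\mathbb C\setminus S}$, such that
$$
\rho>0\text{ on }S,\qquad U=2\log|z|+O(1)\text{ at infinity},\qquad V-U\asymp\operatorname{dist}(\cdot,\Gamma)^2 .
$$
Put $\check V=V$ on $S$ and $\check V=U$ elsewhere. Then $\mu=\pi^{-1}\rho1_SdA$ is a probability measure and $G_\mu=\partial\check V$.

Under conditions 1 and 2 the weight $e^{-NV}$ is admissible. Take for $U$ the exterior potential $2\int\log|z-y|\,d\mu+\text{const}$, continued across $\Gamma$. The difference $V-U$ vanishes with its gradient on $\Gamma$ and has positive Laplacian. It grows quadratically and has no exterior critical point, so it is positive outside $S$.

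We use the following notation.

- $d=\operatorname{dist}(\cdot,S)$.
- $\phi$ is a conformal map of the exterior of $S$ onto $\{|\zeta|>1\}$ fixing $\infty$, continued across $\Gamma$, and $g=\log|\phi|$.
- $P$ is the projection of $L^2(w)$ onto the subspace $\mathcal H$ of entire functions.
- $\mathcal P_n$ is the space of polynomials of degree less than $n$.
- $D=h\partial-\partial W=-(h\bar\partial)^*$.

Constants are locally uniform in the data, and $N$ is large.

### 3.1. The exclusion principle

Let $\Lambda(z)=\sup_{u\in\mathcal H}|u(z)|^2w(z)/\|u\|^2$. Remove the harmonic part of the second-order Taylor polynomial of $W$, and apply the sub-mean inequality on discs of radii $N^{-1/2}$ and $N^{-2/5}$. This gives
$$
\Lambda\le CN\ \text{ on }\mathbb C,\qquad \Lambda\le\tfrac N\pi(\rho+CN^{-1/5})\ \text{ near }S. \tag{3.1}
$$
Tile the plane by squares $Q$ of side $\ell=N^{-1/8}$. Let $n_Q$ be the number of particles in $Q$, and let $\Lambda_Q=\int_Q\Lambda$. A configuration is *regular* if $n_Q\le\Lambda_Q+N\ell^3$ for all $Q$.

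**Lemma 3.1.** *Let $|\Psi|^2w^{\otimes N}$ be a probability density, with $\Psi$ entire and antisymmetric. Its correlation functions satisfy*
$$
\varrho_{l+1}(x,y_1,\dots,y_l)\le\Lambda(x)\varrho_l(y_1,\dots,y_l),\qquad \varrho_0=1. \tag{3.2}
$$
*Irregular configurations have probability at most $e^{-c\sqrt N}$.*

*Proof.* The one-particle density matrix of a unit vector in an exterior power of $\mathcal H$ is at most $P$. Applying this after freezing $l$ variables gives (3.2).

With $a=\lfloor N\ell^3/2\rfloor$, the $a$-th factorial moment of $n_Q$ is therefore at most $\Lambda_Q^{a-1}\mathbb En_Q$. Since $\Lambda_Q\le CN\ell^2$, the event $n_Q>\Lambda_Q+N\ell^3$ has probability at most $(1+c\ell)^{1-a}\mathbb En_Q$. Sum over $Q$ and use $a\ell\asymp\sqrt N$. ∎

### 3.2. Polynomials

The next estimates are of a standard kind; compare [HM], [AHM]. Set $m=\lceil\sqrt N(\log N)^{1/3}\rceil$.

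**Lemma 3.2.**

**(a)** *If $h^{1/4}\le\eta\le1$ and $\deg p\le(1+\eta)N$, then for every $q$,*
$$
\int_{d\ge C\eta}(1+|z|)^q|p|^2w\le C_qe^{-c\sqrt N}\|p\|^2 .
$$

**(b)** *Uniformly for $p\in\mathcal P_{N-m}$,*
$$
\int_{g\ge-\sqrt h}\big(1+|g|/\sqrt h\big)|p|^2w=o(1)\|p\|^2 .
$$

**(c)** *Let $\sigma>0$ be small and $n\ge N(1+\sigma^{2/3})$. Every Lipschitz function $u$ supported in $\{d\le\sigma\}$ satisfies $\operatorname{dist}(u,\mathcal P_n)^2\le Ch\|\bar\partial u\|^2$.*

**(d)** *If $\gamma\in L^2$ is supported in $S$, then $\bar\partial v=\gamma$ has a solution with $v=O(|z|^{N-m-2})$ at infinity and $\|v\|\le N^{o(1)}\|\gamma\|$.*

*Proof.* Let $\deg p\le n$, and let $M(s)$ be the mean of $|p|^2e^{-NU}$ over $\{g=s\}$ with respect to $\arg\phi$. The function $|p|^2e^{-NU-2(n-N)g}$ is subharmonic and bounded at infinity. Hence $e^{-2(n-N)s}M(s)$ is non-increasing.

For (a), comparison with the levels in $[0,\sqrt h]$ gives $M(s)\le Ch^{-1/2}e^{2\eta Ns}\|p\|^2$ for $s\ge\sqrt h$. For (b), comparison with the levels in $[-3\sqrt h,-2\sqrt h]$ gives $M(s)\le Ch^{-1/2}e^{-2m\sqrt h}\|p\|^2$ for $s\ge-\sqrt h$. Both claims follow by integration, since $V-U\asymp(e^s-1)^2$ on $\{g=s\}$.

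For the other two parts we use Hörmander's theorem [Ho]: if $\Phi\in C^{1,1}_{\rm loc}$ is subharmonic, then $\bar\partial v=\gamma$ has a solution with
$$
\int|v|^2e^{-\Phi}\le\int\frac{|\gamma|^2e^{-\Phi}}{\partial\bar\partial\Phi}, \tag{3.3}
$$
whenever the right side is finite.

For (c), choose $c_0\in(0,1]$ with $c_0g^2\le V-U$ outside $S$. Take $0\le\theta(g)\le1$, equal to $1$ where $d\le\sigma$ and to $0$ where $g\ge\sigma^{2/3}$, with $g\theta'$ and $g^2\theta''$ of size $O(1/|\log\sigma|)$. Define $\psi=0$ on $S$ and
$$
\psi=\theta(V-U)+(1-\theta)c_0g^2\qquad\text{for }0\le g\le\sigma^{2/3}.
$$
Continue $\psi$ by the tangent affine function of $g$. The terms of $\partial\bar\partial\psi$ containing derivatives of $\theta$ are $O(1/|\log\sigma|)$, so $\Phi=N(\check V+\psi)$ is subharmonic. Moreover $\Phi\le NV$, with equality on $\{d\le\sigma\}$. Apply (3.3) to $\gamma=\bar\partial u$. The growth of $\Phi$ forces the entire function $u-v$ to lie in $\mathcal P_n$.

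For (d), let $\delta=C_0m/N$. Truncate $g$ smoothly to a function $g_\delta$ that equals $g$ outside $S$ and satisfies $-2\delta\le g_\delta\le0$ and $|\partial\bar\partial g_\delta|\le C/\delta$ on $S$. For large $C_0$, the function $\Phi=N\check V-2mg_\delta$ has $\partial\bar\partial\Phi\ge cN1_S$. Also $\Phi\ge NV$ on $S$, and $\Phi\le NV+Cm^2/N$ everywhere. Now (3.3) gives the norm bound. The growth bound holds because $v$ is holomorphic outside $S$ and $\Phi=2(N-m)\log|z|+O(1)$ at infinity. ∎

## 4. Proof of Theorem 2.3

We may assume that $V=|z|^2$ outside a large disc. Indeed, by Lemma 3.2(a), such a change alters $\mathbb EF^2$ and $\mathbb E|F|^2$ by $O(e^{-c\sqrt N})\mathbb E|F|^2$, and alters $\mathbb EF$ by $O(e^{-c\sqrt N})(\mathbb E|F|^2)^{1/2}$. The new weight is admissible and is analytic near $\Gamma$.

### 4.1. Deforming the weight

Put $G=\partial U$. We consider finite sums
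$$
\mathcal B=\sum_{a=0}^2\sum_jh^a\gamma_{aj}(z)\,(\phi/\phi')^j(-h\partial-G)^j,\qquad\gamma_{00}=0,\quad\gamma_{01}=1, \tag{4.1}
$$
where the $\gamma_{aj}$ are bounded and holomorphic near $\overline{\mathbb C\setminus S}$. They will be chosen by a hierarchy of boundary problems, similar to the one Hedenmalm and Wennman [HW] use for planar orthogonal polynomials.

**Proposition 4.1.** *Let $L\in\mathbb N$. There are an operator (4.1) and a smooth family of uniformly admissible weights $w_t=e^{-NW_t}$, $0\le t\le t_0$, with $W_0=V$ and with curves $\Gamma_t$, such that:*

**(a)** *$\dot W_t=\psi_t+O(h)$ with $\psi_t\asymp\min(s_t,1)$, where $s_t$ is the signed distance to $\Gamma_t$, positive outside;*

**(b)** *the coefficients of $h^0,h^1,h^2$ in $w_t^{-1}\mathcal Bw_t-\dot W_t$ vanish to order $L$ on $\Gamma_t$.*

*The time $t_0>0$ does not depend on $N$.*

*Proof.* Write $\kappa[W]=e^{NW}\mathcal Be^{-NW}$. This is a polynomial in $h$ and the derivatives of $W$. Its leading term is $b(z,\partial W)$, where
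$$
b(z,\zeta)=(\phi/\phi')(\zeta-G)+O\big((\zeta-G)^2\big). \tag{4.2}
$$

*Choice of $\mathcal B$.* The function $y=(\phi/\phi')(\partial V-G)$ vanishes on $\Gamma$. Comparing $\bar\partial$-derivatives gives
$$
y=\lambda g+O(g^2),\qquad\lambda=2\rho|\phi/\phi'|^2>0.
$$
The term $(a,j)$ of (4.1) contributes $h^a\gamma_{aj}y^j+O(h^{a+1})$ to $\kappa[V]$.

We proceed in lexicographic order of $(a,j)$, beginning with $(0,2)$. Suppose the imaginary part of the coefficient of $h^a$ is $eg^j+O(g^{j+1})$. Solve the exterior Dirichlet problem $\operatorname{Im}\gamma_{aj}=-e\lambda^{-j}$ on $\Gamma$. The data are analytic, so $\gamma_{aj}$ extends across $\Gamma$. After finitely many steps, the first three coefficients of $\operatorname{Im}\kappa[V]$ vanish to order $L+4$ on $\Gamma$.

*The local flow.* In a collar of $\Gamma$ we solve
$$
\dot W=\operatorname{Re}\kappa[W]+O(h^3),\qquad W=V^{(0)}+hV^{(1)}+h^2V^{(2)},\qquad W_0=V.
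$$
The first equation is the real Hamilton–Jacobi equation $\dot V^{(0)}=\operatorname{Re}b(z,\partial V^{(0)})$. The other two are linear transport equations. The method of characteristics gives analytic solutions for a short time.

The real operator $\mathcal L=h\partial_t+\frac12(\mathcal B+\bar{\mathcal B})$ commutes with $\mathcal B$, because $\mathcal B$ is holomorphic and independent of $t$. We have $\mathcal Lw=h^3ew$, where $e$ is a polynomial in $h$ with smooth coefficients. With $\kappa=\kappa[W]$ it follows that
$$
[\mathcal L,\kappa]w=h^3[\mathcal B,e]w=O(h^4)w .
$$
Dividing by $hw$ gives
$$
(\partial_t+T_1+hT_2+h^2T_3)\kappa=O(h^3),
$$
where $T_1$ is a real vector field and $T_j$ is a real differential operator of order at most $j$.

Let $\Gamma_t$ be the image of $\Gamma$ under the flow of $T_1$. Taking imaginary parts, we see that the coefficient of $h^a$ in $\operatorname{Im}\kappa$ vanishes on $\Gamma_t$ to order $L+4-2a$. This proves (b).

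The leading coefficient of $\kappa$ is constant along the flow, so it vanishes on $\Gamma_t$. For small $t$, (4.2) then gives $\partial V^{(0)}=G$ on $\Gamma_t$. Thus $V^{(0)}-U$ is constant there and has zero gradient. By continuity, $\dot V^{(0)}\asymp s_t$ in a fixed smaller collar.

*The global weight.* Let $0\le\chi\le1$ be supported in that collar and equal to $1$ near $\Gamma$. Replace $W_t$ by
$$
V+\chi(W_t-V)+t(1-\chi)\operatorname{sgn}s_0 .
$$
Then (a) holds. For small $t$ the weight is admissible, with $U$ changed by a constant. ∎

Until Section 4.5 we fix $t$ and omit it. The objects of Section 3, and the expectation $\mathbb E$, now refer to $w_t$. The operator $\mathcal B$ does not change.

### 4.2. An almost holomorphic operator

Set $J=240$, and take $L$ large in terms of $J$.

**Lemma 4.2.** *There is a differential operator $\mathcal A$ on $\mathbb C$, involving only powers of $\partial$ and having $C^1$ coefficients, with the following properties.*

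**(a)** *Outside $S$, it is the formal transpose of $\mathcal B$.*

**(b)** *$\mathcal A=\kappa+D\mathcal A'$, where $\kappa$ is a function and $|\kappa-\dot W|\le C(h^3+\omega)$. Here $\omega=d^{16}+d^{\,q}$ for some fixed $q\ge16$.*

**(c)** *$[\bar\partial,\mathcal A]=\sum_{a+j\ge J}h^ae_{aj}D^j$, a finite sum with bounded coefficients supported in $S$.*

*Proof.* Any polynomial $\mathcal A$ in $h\partial$ can be written as $\kappa+D\mathcal A'$, with $\kappa=w^{-1}({}^t\!\mathcal A\,w)$. We call $\kappa$ its symbol.

Multiply ${}^t\mathcal B$ by a cutoff equal to $1$ near $\overline{\mathbb C\setminus S}$ and supported where $\mathcal B$ is defined. Let $\kappa'$ be the resulting symbol. Add the function $1_S(\dot W-\kappa')$, with all powers $h^a$, $a\ge3$, discarded. By Proposition 4.1(b), this function is of class $C^{L-1}$, and properties (a) and (b) hold. The commutator with $\bar\partial$ is supported in $S$.

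Write the commutator as a sum of monomials $h^aD^j\circ e$, and give such a monomial the weight $a+j$. Since $[\bar\partial,D]=-\rho+O(h)$ and $[D,e]=h\,\partial e$,
$$
\Big[\bar\partial,\;h^aD^{j+1}\circ\frac e{(j+1)\rho}\Big]=-h^aD^j\circ e+\cdots .
$$
Each omitted monomial has either larger weight, or the same weight and smaller $j$. Adding the operator inside this commutator preserves the symbol and changes nothing outside $S$.

In this way we remove all monomials of weight less than $J$. Finally we move the coefficients to the left, which preserves weights. The number of derivatives lost by the non-smooth coefficients depends only on $J$. ∎

### 4.3. A Ward identity

Put
$$
Y=\sum_i\dot W(z_i)-\mathbb E\sum_i\dot W(z_i),\qquad X=\sum_i\omega(z_i).
$$
Lemma 3.2(a) with $\eta=h^{1/4}$ gives $\mathbb EX=O(h^3)$. The next estimate comes from a higher-order version of the Ward identity in [AHM].

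**Proposition 4.3.** *There is $C_1$ such that every symmetric holomorphic polynomial $F$ satisfies*
$$
|\mathbb E\,F^2Y|\le C_1\,\mathbb E\,|F|^2(X+h^2).
$$

*Proof.* *Step 1: a pointwise identity.* Fix distinct points $z_i$, and let $\mathsf p(z)=\prod_i(z-z_i)$. Write $\mathcal A=\sum a_j\partial^j$ and $\tilde{\mathcal A}=\sum a_j\partial^{j+1}/(j+1)$, so that $[\tilde{\mathcal A},z]=\mathcal A$. If $\mathcal A_i$ denotes $\mathcal A$ acting on $z_i$, then
$$
\bar\partial\,\frac{\tilde{\mathcal A}\mathsf p}{\mathsf p}=\pi\sum_i\frac{\mathcal A_i\Delta}{\Delta}\,\delta_{z_i}+\frac{[\bar\partial,\tilde{\mathcal A}]\mathsf p}{\mathsf p}.
$$
Outside $S$ the coefficient $a_j$ is holomorphic and $O(|z|^j)$. Hence $z\tilde{\mathcal A}\mathsf p/\mathsf p$ has a limit at infinity which is independent of the configuration.

The commutator with $z$ determines a polynomial in $\partial$ up to a multiplication operator. Thus $[\bar\partial,\tilde{\mathcal A}]$ equals $N\sum h^ae_{aj}D^{j+1}/(j+1)$ plus a fixed function supported in $S$. Integrating over the plane, we obtain
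$$
\sum_i\frac{\mathcal A_i\Delta}{\Delta}=c_N+R,\qquad|R|\le CN\sum_{a+j\ge J}h^a\int_S\Big|\frac{D^{j+1}\mathsf p}{\mathsf p}\Big|\,dA, \tag{4.3}
$$
where $c_N$ is independent of the configuration.

The range of $D$ is orthogonal to holomorphic functions. By Lemma 4.2(b), every holomorphic polynomial $H$ therefore satisfies
$$
\mathbb E\,\bar H\Big(\sum_i\kappa(z_i)-c_N\Big)=\mathbb E\,\bar HR .
$$
Use this with $H=F^2$ and with $H=1$, and replace $\kappa$ by the real function $\dot W$. The proposition is reduced to
$$
\mathbb E'|R|\le C(\mathbb E'X+h^2), \tag{4.4}
$$
where $\mathbb E'$ is expectation for the probability measure proportional to $|F|^2\mathbb P$. Lemma 3.1 applies to this measure.

*Step 2: near and far particles.* Fix $z\in S$ and put $r=N^{-1/32}$. Call $z_i$ *near* if $|z_i-z|\le r$, and *far* otherwise. Set
$$
A_l=h^l\sum_{\substack{i_1,\dots,i_l\text{ near}\\ \text{distinct}}}\ \prod_{b=1}^l\frac1{|z-z_{i_b}|},\qquad
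\xi=h\sum_{\rm far}\frac1{z-z_i}-\partial W(z),\qquad
X_z=\sum_{\rm far}\min(d(z_i),1)^{16}.
$$
With the set of far particles held fixed, $|(h\partial)^k\xi|\le Ch^kr^{-k-1}\le Cr^{k+1}$ for $k\ge1$. Leibniz' rule gives
$$
|D^{j+1}\mathsf p/\mathsf p|\le C\sum_{l\le j+1}A_l\,(|\xi|+r)^{j+1-l}. \tag{4.5}
$$
By (3.1) and (3.2),
$$
\mathbb E'A_l\le Cr^l,\qquad\mathbb E'A_lX_z\le C\,\mathbb E'X,\qquad\mathbb E'A_l^{3/2}\le N^C. \tag{4.6}
$$
Also $|\xi|\le C/r$. By Hölder's inequality, irregular configurations contribute $O(e^{-c\sqrt N})$ to the mean of (4.5).

*Step 3: regular configurations.* Spread the mass $hn_Q$ uniformly over each square $Q$, and call the resulting probability density $\nu$. By (3.1), $\nu\le C$ everywhere, and $\nu\le\rho/\pi+C\ell$ on $S$. Hence
$$
\|\nu-\mu\|_{L^1}=2\|(\nu-\mu)_+\|_{L^1}\le2\nu(\mathbb C\setminus S)+C\ell .
$$
For $r\le s\le1$ we have $\nu(\mathbb C\setminus S)\le Cs+hX_zs^{-16}$. Taking $s=\max\{r,(hX_z)^{1/17}\}$ gives $\|\nu-\mu\|_{L^1}\le Cs$.

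Since $\partial W(z)=G_\mu(z)+O(h)$ and both densities are bounded,
$$
|\xi|\le\int\frac{|\nu-\mu|(y)}{|z-y|}\,dA(y)+C(r+\ell r^{-2})\le Cs^{1/2}.
$$
As $hX_z\le1$, it follows that $(|\xi|+r)^k\le C_k(r^{(k-34)/2}+hX_z)$ for every $k\ge0$.

By (4.5) and (4.6), for $a+j\ge J$,
$$
h^a\,\mathbb E'|D^{j+1}\mathsf p/\mathsf p|\le Cr^{(J-34)/2}+Ch\,\mathbb E'X\le Ch(h^2+\mathbb E'X).
$$
Inserting this in (4.3) proves (4.4). ∎

### 4.4. A gap at the Fermi level

**Proposition 4.4.** *There is $\eta>0$ with the following property. If $F$ is a symmetric holomorphic polynomial of degree at most $\eta N$ in each variable, and $\mathbb EF=0$, then*
$$
\mathbb E|F|^2Y\ge2C_1\mathbb E|F|^2X+\tfrac h4\,\mathbb E|F|^2 .
$$

*Proof.* Let $k=\dot W-2C_1\min(\omega,\varepsilon)$, with $\varepsilon>0$ fixed so small that $k$ also satisfies Proposition 4.1(a). The operator $T=Pk$ is bounded and self-adjoint on $\mathcal H$. Put $n_-=N-m$ and $n_+=N+\lfloor N^{3/4}\rfloor$.

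*Degrees near $N$.* By (4.1), $\mathcal Az^n=E_nz^n+O(|z|^{n-1})$ at infinity, where
$$
E_n=\sum_{a,j}h^a\gamma_{aj}(\infty)\prod_{l=1}^jh(n+l-N).
$$
Hence $E_N=O(h)$, and $E_{n+1}-E_n=h(1+o(1))$ uniformly for $n_-\le n\le n_+$.

Let $\deg p\le n$, where $n_--1\le n<n_+$. Cauchy estimates on discs of radius $\sqrt h$ give $\|1_SD^jp\|\le Ch^{j/2}\|p\|$. By Lemma 4.2(c), $\bar\partial\mathcal Ap$ is supported in $S$ and has norm $O(h^{J/2})\|p\|$.

Correct $\mathcal Ap$ by the function $v$ of Lemma 3.2(d). The entire function $\mathcal Ap-v$ lies in $E_np+\mathcal P_n$. Moreover $P\mathcal Ap=P(\kappa p)$, and $\|(\kappa-k)p\|\le Ch^3\|p\|$ by Lemmas 4.2(b) and 3.2(a). Therefore
$$
\operatorname{dist}(Tp-E_np,\mathcal P_n)\le Ch^3\|p\|. \tag{4.7}
$$
Let $\pi_n$ be the orthonormal polynomial of degree $n$. Self-adjointness and (4.7), used for $n$ and $n-1$, give $T\pi_n=E_n\pi_n+O(h^3)$ for $n_-\le n<n_+$.

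*Low degrees.* We have $k\le C(|g|+h)$ on $\mathbb C$, and $k\le-c\sqrt h$ on the part of $S$ enclosed by $\{g=-\sqrt h\}$. By Lemma 3.2(b), the compression of $T$ to $\mathcal P_{n_-}$ is at most $-c\sqrt h$.

*High degrees.* Let $u\in\mathcal H\ominus\mathcal P_{n_+}$. Put $\sigma=h^{2/5}$ and $\chi=(\sigma-s_t)_+$. Since $N(1+\sigma^{2/3})\le n_+$, Lemma 3.2(c) gives
$$
\langle\chi u,u\rangle\le\operatorname{dist}(\chi u,\mathcal P_{n_+})\,\|u\|\le C\sqrt h\,\|u\|^2 .
$$
Since $k\ge c\sigma-C\chi$, the compression of $T$ to this space is at least $c\sigma/2$.

*The $N$-particle operator.* Let $T^0$ be the direct sum of these two compressions and the operator $\pi_n\mapsto(\operatorname{Re}E_n)\pi_n$, $n_-\le n<n_+$. Then
$$
\|T-T^0\|\le Ch^3N^{3/8}=o(h^2).
$$
The operator $T^0$ preserves $\mathcal P_N$. Its spectrum on $\mathcal H\ominus\mathcal P_N$ lies at least $h/2$ above its spectrum on $\mathcal P_N$. Thus $\Delta$ is the ground state of $\sum_iT_i^0$ on $\bigwedge^N\mathcal H$, and the gap above it is at least $h/2$.

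Since $F\Delta\perp\Delta$, we obtain
$$
\mathbb E|F|^2\Big(\sum_ik(z_i)-\mathbb E\sum_ik(z_i)\Big)\ge\tfrac h3\,\mathbb E|F|^2 .
$$
Finally, $\mathbb EX=O(h^3)$. For small $\eta$, Lemma 3.2(a) shows that replacing $\min(\omega,\varepsilon)$ by $\omega$ costs only $O(e^{-c\sqrt N})\mathbb E|F|^2$. ∎

### 4.5. End of the proof

All constants above are uniform in $t\in[0,t_0]$. Let $F$ be as in Theorem 2.3, and set
$$
F_t=F-\mathbb E_tF,\qquad v(t)=\mathbb E_t|F_t|^2,\qquad\beta(t)=\mathbb E_tF_t^2 .
$$
The derivative of the centring constant contributes nothing, so
$$
v'=-N\,\mathbb E_t|F_t|^2Y,\qquad\beta'=-N\,\mathbb E_tF_t^2Y .
$$
Propositions 4.3 and 4.4 give $v'\le-v/4$ and $|\beta'|\le-v'/2$. Since $|\beta(t_0)|\le v(t_0)$,
$$
|\beta(0)|\le v(t_0)+\tfrac12\big(v(0)-v(t_0)\big)\le\tfrac12\big(1+e^{-t_0/4}\big)v(0).\qquad∎
$$

## 5. Proof of Theorems 2.2 and 2.1

### 5.1. Proof of Theorem 2.2

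We return to the original weight $w=e^{-NV}$. Since $\rho\ge c$, Hörmander's estimate and integration by parts give
$$
\|u-Pu\|^2\le Ch\|\bar\partial u\|^2,\qquad\|Du\|^2=h^2\|\bar\partial u\|^2+h\langle\rho u,u\rangle. \tag{5.1}
$$
The form $h^2\|\bar\partial u\|^2$ is the usual weighted form of a Pauli operator; see for instance [EKP], [HKS].

Suppose the theorem fails. Then there is a sequence of pairs $(N,f)$ with
$$
\mathbb Ef=0,\qquad\mathbb Ef^2=1,\qquad\epsilon:=h\,\mathbb E|\nabla f|^2\to0 .
$$
Put $\mathbb Q=f^2\mathbb P$, $\Psi=Z_N^{-1/2}f\Delta$, and
$$
\xi_i=\frac{D_i\Delta}\Delta=h\sum_{j\ne i}\frac1{z_i-z_j}-\partial V(z_i).
$$
Since $\Delta$ is holomorphic, $h\sum_i\|\bar\partial_i\Psi\|^2=\epsilon/4$. For a smooth function $0\le\chi\le1$ with bounded gradient, apply the second formula in (5.1) to $\chi(z_i)\Psi$. The product rule gives
$$
\mathbb E_{\mathbb Q}\sum_i\chi(z_i)^2|\xi_i|^2\le Ch\Big(\epsilon+\|\nabla\chi\|_\infty^2+\mathbb E_{\mathbb Q}\sum_i\chi(z_i)^2\Big). \tag{5.2}
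$$
For any function $\alpha$, symmetrization gives
$$
\sum_i\alpha(z_i)\xi_i=\frac h2\sum_{i\ne j}\frac{\alpha(z_i)-\alpha(z_j)}{z_i-z_j}-\sum_i(\alpha\,\partial V)(z_i). \tag{5.3}
$$

*Step 1: bounded $N$.* Suppose $N$ is constant along a subsequence. Use (5.2) with $\chi=1$ and (5.3) with $\alpha(z)=z$. These bound the second moments of $\mathbb Q$.

The functions $\Psi$ are bounded in $H^1_{\rm loc}$, so a subsequence converges in $L^2(w^{\otimes N})$. The limit is entire and antisymmetric, and its quotient by $\Delta$ is real. That quotient is constant, contrary to the normalization of $f$. We may therefore assume that $N\to\infty$.

*Step 2: the empirical measure.* Every orthogonal projection $\Pi$ satisfies
$$
1-\Pi^{\otimes N}\le\sum_i(1-\Pi_i). \tag{5.4}
$$
With (5.1), this gives $\|\Psi-P^{\otimes N}\Psi\|\to0$. By Lemma 3.1, the configuration is regular with $\mathbb Q$-probability tending to $1$. By (5.2), $h\sum|\xi_i|^2\to0$ in probability.

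Consider any sequence of regular configurations with $h\sum|\xi_i|^2\to0$. By (5.3) with $\alpha(z)=z$, its empirical measures have bounded second moments. Every limit $\nu$ has bounded density, by regularity. Passing to the limit in (5.3) gives
$$
\int\alpha\,(G_\nu-\partial V)\,d\nu=0\qquad(\alpha\in C_c^\infty).
$$
So $\nu$ is stationary, and $\nu=\mu$ by condition 3. Hence $h\sum\delta_{z_i}\to\mu$ in $\mathbb Q$-probability.

*Step 3: outlying particles.* Let $\chi$ vanish near $S$ and equal $1$ near infinity. By Step 2 and (5.2), $\sum\chi(z_i)^2|\xi_i|^2\to0$ in probability. Step 2 and regularity also give
$$
\sup_z\Big|h\sum_{|z_j-z|>\ell}\frac1{z-z_j}-G_\mu(z)\Big|\to0\quad\text{in probability}.
$$
By condition 2, the function $\alpha=\chi^2\,\overline{(G_\mu-\partial V)}/|G_\mu-\partial V|$ is Lipschitz.

In $\sum\alpha(z_i)\xi_i$, symmetrize only the pairs at distance at most $\ell$. In a regular configuration each particle belongs to at most $CN\ell^2$ such pairs. Writing $n_\chi=\#\{i:z_i\in\operatorname{supp}\chi\}$, we obtain, with probability tending to $1$,
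$$
\operatorname{Re}\sum_i\alpha(z_i)\xi_i\ge c\sum_i\chi(z_i)^2-C\ell^2n_\chi .
$$
The Cauchy–Schwarz inequality then gives
$$
\sum_i\chi(z_i)^2\le o(1)+CN^{-1/4}n_\chi .
$$
Apply this to five nested cutoffs, starting from $n_\chi\le N$. For every fixed $\sigma>0$, we conclude that
$$
\mathbb Q\big(\max_id(z_i)\ge\sigma/2\big)\to0. \tag{5.5}
$$

*Step 4: the contradiction.* Take $\eta$ from Theorem 2.3, and a small $\sigma$ with $\sigma^{2/3}\le\eta/2$. Choose a smooth $0\le\theta\le1$, equal to $1$ on $\{d\le\sigma/2\}$ and supported in $\{d\le\sigma\}$. Put $\tilde\Psi=\Psi\prod_i\theta(z_i)$.

The squared gradient of the product is at most $CN$, and it vanishes off the event in (5.5). Hence
$$
\|\tilde\Psi-\Psi\|\to0,\qquad h\sum_i\|\bar\partial_i\tilde\Psi\|^2\to0 .
$$
Let $\Pi$ be the projection onto $\mathcal P_{\lceil(1+\eta/2)N\rceil}$. Lemma 3.2(c) and (5.4) give $\|\tilde\Psi-\Pi^{\otimes N}\tilde\Psi\|\to0$.

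The antisymmetric polynomial $\Pi^{\otimes N}\tilde\Psi$ equals $Z_N^{-1/2}F\Delta$, with $F$ as in Theorem 2.3, and $\mathbb E|F-f|^2\to0$. Since $f$ is real, we have $\mathbb EF\to0$, $\mathbb EF^2\to1$ and $\mathbb E|F|^2\to1$. This contradicts Theorem 2.3. ∎

### 5.2. Proof of Theorem 2.1

Assumption 1 holds, so it remains to verify conditions 1–3. We adapt the gradient map argument of Lewy and Stampacchia [LS].

Let $\nu$ be stationary, with support $K$. Its Cauchy transform is bounded and continuous, so $K$ is compact. The map $\partial V$ is an orientation-reversing diffeomorphism of $\mathbb C$. Hence
$$
\Sigma=(\partial V)^{-1}\circ G_\nu
$$
is a continuous map from the Riemann sphere into $\mathbb C$. It fixes $K$ pointwise. On each complementary component it is non-constant and open, and has negative local degrees.

Given such a component $\Omega$, let $\Sigma_\Omega$ equal $\Sigma$ on $\Omega$ and the identity elsewhere. If $\Omega$ were bounded, $\Sigma_\Omega$ would have degree $1$. But counting the preimages of a point of $\Omega$ gives a non-positive degree. So the only component $\Omega$ is the one containing $\infty$.

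For that component, $\Sigma_\Omega$ omits $\infty$ and has degree $0$. Points of $\Omega$ therefore have no preimage, and points outside $\bar\Omega$ have exactly one preimage in $\Omega$. Thus $\Sigma$ maps $\Omega$ homeomorphically onto the interior of $K$. This interior is connected, and it is dense in $K$ because $\Sigma$ fixes $\partial\Omega$.

The function $u=V-2\int\log|\cdot-y|\,d\nu(y)$ has zero gradient on $K$, so it is constant there. It has no other critical point, since $\Sigma$ has no fixed point in $\Omega$. As $u\to\infty$ at infinity, $K$ is exactly the set where $u$ is minimal. These are the Euler–Lagrange conditions, so $\nu=\mu$. This proves conditions 2 and 3.

The function $u-\min u$ solves the obstacle problem with right side $4\rho$. Suppose $z_0\in\partial K$ is a singular point in the sense of [Ca]. Along a sequence of scales, the blow-ups at $z_0$ converge in $C^1_{\rm loc}$ to a quadratic polynomial with Laplacian $4\rho(z_0)$.

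The corresponding blow-ups of $G_\mu=\partial V-\partial u$ converge to a complex-linear map. This map is non-zero, because $K$ meets every small circle about $z_0$ and $G_\mu=\partial V$ on $K$. The blow-ups of $\Sigma$ thus converge to an invertible linear map, so the image of $\Sigma$ contains a neighbourhood of $z_0$. This is impossible, since the image lies in $K$.

All boundary points are therefore regular, and $\partial K$ is analytic by [Ca] and [KN]. Both the interior and the complement of $K$ are connected, so condition 1 follows. ∎

## 6. Quadratic potentials

For the elliptic Ginibre ensemble, a matrix model gives the exact gap.

**Proposition 6.1.** *Let $V=|z|^2-\tau\operatorname{Re}z^2$ with $0\le\tau<1$. Then $\lambda_N(V)=2(1-\tau)$ for every $N$.*

*Proof.* By the Schur decomposition, $\mathbb P$ is the eigenvalue law of a matrix $M$ with density proportional to
$$
\exp\big(-N\operatorname{tr}MM^*+N\tau\operatorname{Re}\operatorname{tr}M^2\big).
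$$
In an orthonormal basis of Hermitian matrices, the coordinates of $M$ are independent complex Gaussians $\zeta$ with $\mathbb E\zeta^2=\tau\,\mathbb E|\zeta|^2$. A symmetric polynomial $F$ of the eigenvalues is a holomorphic polynomial in these coordinates.

Wick monomials diagonalize both $\mathbb EF^2$ and $\mathbb E|F|^2$, with ratio $\tau^j$ in degree $j$. Hence $|\mathbb EF^2|\le\tau\,\mathbb E|F|^2$ whenever $\mathbb EF=0$. By density of polynomials in this Gaussian space, the bound extends to symmetric entire $F\in L^2(\mathbb P)$.

Let $f$ be real, symmetric and centred, and define $F$ by $F\Delta=P^{\otimes N}(f\Delta)$. In $L^2(\mathbb P)$,
$$
\|F\|^2=\mathbb E\,f\operatorname{Re}F\le\sqrt{(1+\tau)/2}\;\|f\|\,\|F\| .
$$
Together with (3.3) and (5.4), this gives
$$
\tfrac{1-\tau}2\|f\|^2\le\|f-F\|^2\le\tfrac h4\,\mathbb E|\nabla f|^2 .
$$
Equality holds for $f=\sum\operatorname{Re}z_i$. ∎

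## 7. Conclusion

For determinantal planar Coulomb gases with real-analytic potentials of bounded Hessian, uniform convexity gives a relaxation rate independent of $N$, as it does on the real line. No symmetry or smallness condition is needed.

Our constant is not explicit. Proposition 6.1 raises the question whether $\operatorname{Hess}V\ge c$ always implies $\lambda_N(V)\ge c$. We have not treated potentials that are only smooth, droplets with holes, or other temperatures.
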